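# A double-well quasi-potential for the two-species exclusion process with open boundaries

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove spontaneous symmetry breaking in the bridge model of Evans, Foster, Godrèche and Mukamel, with all rates fixed as the size $N$ grows. For any entry and exchange rates and a small exit rate, the stationary state splits into two phases, and the passage between them takes a time exponential in $N$. As the exit rate then tends to zero, the quasi-potential of the order parameter converges to an explicit double well. For unit exchange rate we give explicit regions with and without symmetry breaking, whose boundaries agree to second order at small entry rate.

## 1 Introduction

Let $\alpha,\beta,q>0$. Each of the sites $1,\dots,N$ is empty, or carries one particle of charge $+$ or $-$. Neighbouring sites evolve by
$$+0\xrightarrow{\,1\,}0+,\qquad 0-\xrightarrow{\,1\,}-0,\qquad +-\xrightarrow{\,q\,}-+,\tag{1}$$
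and the end sites by
$$\text{site }1:\quad 0\xrightarrow{\,\alpha\,}+,\quad -\xrightarrow{\,\beta\,}0;\qquad\qquad \text{site }N:\quad 0\xrightarrow{\,\alpha\,}-,\quad +\xrightarrow{\,\beta\,}0.\tag{2}$$
This is the bridge model of [6]. Its rules are invariant under the *mirror map*, which reverses space and exchanges the charges. For $q=1$, each species moves in the bulk as a totally asymmetric exclusion process (TASEP), and its entry rate depends on the other species.

For a single species, Derrida, Lebowitz and Speer [4] computed the stationary large deviation functional. Bahadoran [2] identified it as a quasi-potential, in the sense of [7], for a conservation law with boundary conditions. It is nonlocal and may be nonconvex. However, its zero set is either one profile or a connected family of shocks, so no barrier separates its minimizers. One is led to ask whether the quasi-potential of a one-dimensional boundary-driven exclusion process can have separated wells. For a short-range Gibbs measure on a line this is impossible.

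The bridge model was proposed in 1995 as an example. Mean-field theory and simulations [6] indicate that, for small $\beta$, one species jams the system and keeps the other out for an exponentially long time. The rate function of the density difference was studied numerically in [1].

Exact results were obtained in two simplified settings. Godrèche et al. [9] let $\beta\to0$ at fixed $N$. The model then reduces to a planar random walk, whose flip time they showed to be exponential. Großkinsky, Schütz and Willmann [10] proved symmetry breaking for a discrete-time variant with deterministic bulk dynamics. To our knowledge, there is no proof for (1)–(2) with fixed rates and $N\to\infty$. In that regime, a number of vacancies proportional to $N$ is in transit at any time. The reduction to a walk fails, and rare events in the bulk could offer a cheaper way out of the jam.

We give such a proof. Theorem 2.1 covers all $\alpha$ and $q$ when $\beta$ is small, and computes the quasi-potential of the density difference as $N\to\infty$ and then $\beta\to0$. Theorems 2.2 and 2.3 treat $q=1$ under explicit conditions on the rates.

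The optimal fluctuation can be described informally as follows. In the positive phase, the system is nearly full of positive particles, and those that leave are promptly replaced. To leave this phase, a small queue of negative particles must form at site $1$ and stay there. It keeps the entrance closed most of the time, while the positive jam drains at constant speed. The cost is therefore linear in the mass removed.

The main step is to show that the walk of [9] still governs the numbers of particles, up to errors whose exponential cost diverges as $\beta\to0$. We use two supermartingales built from exponentials of the height function, in the spirit of Gärtner's transform [8]. They require no knowledge of the invariant measures or hydrodynamics of (1). For $q=1$ we use instead the variational description of TASEP (see [12]) and a monotone coupling.

Section 2 contains the definitions and results. Section 3 treats small $\beta$, and Section 4 the case $q=1$.

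## 2 The setting and results

**The process.** Let $\eta_x\in\{+,0,-\}$ be the state of site $x$. Let $n_+,n_-,n_0$ be the numbers of sites in each state. The order parameter is
$$M=(n_+-n_-)/N,$$
and $\tau(m)$ is the first time at which $M\le m$. For $s=\pm$, let $A_s(t)$ and $D_s(t)$ count the entries and exits of charge $s$ up to time $t$, so that
$$n_s(t)=n_s(0)+A_s(t)-D_s(t).$$
We write $\oplus$ and $\ominus$ for the configurations filled with one charge. The empty configuration is accessible from every other one. Hence the stationary measure $\pi_N$ is unique, and it is mirror invariant.

**The reduced walk.** When a positive particle exits from a dense block, the vacated site is taken by a negative particle with probability
$$a=\frac{\alpha}{1+\alpha}.$$
Let $P_+,P_-$ be Poisson processes of rate $\beta$, and let $\xi_i^s$ be Bernoulli variables of mean $a$, all independent. Set
$$\Xi_s(k)=\xi^s_1+\dots+\xi^s_k,\qquad X_s(t)=\Xi_{-s}(P_{-s}(t))-P_s(t).$$
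The pair $(X_+,X_-)$ is the walk of [9], without its boundary rules. We have
$$\mathbb E\,e^{-pX_+(t)+p'X_-(t)}=e^{\beta tH(p,p')},\qquad H(p,p')=e^{p}(1-a+ae^{p'})+e^{-p'}(1-a+ae^{-p})-2 .$$
The function
$$\min_{p'}H(p,p')=(1-a)e^p+2\sqrt{a^2+a(1-a)e^p}-2$$
has positive derivative and is negative at $p=0$. Its unique zero is
$$\mu=\log\frac{2}{1+\sqrt{2\alpha/(1+2\alpha)}}>0 .$$
Let $r$ be the minimizer in $p'$ at $p=\mu$. Then
$$H(\mu,r)=\partial_2H(\mu,r)=0,\qquad v:=\partial_1H(\mu,r)>0,\qquad r\ge\mu .\tag{3}$$
The last inequality follows from convexity of $H$, since $H(0,0)=0$ and $\nabla H(0,0)=(1-a)(1,-1)$.

**Quasi-potential.** Define the double well
$$V(m)=\mu\,(1-|m|),\qquad m\in[-1,1].$$
It does not depend on $q$.

**Theorem 2.1.** *Let $\alpha,q>0$ and $\varepsilon\in(0,1)$. There is $\beta_0>0$ such that, for each $\beta\in(0,\beta_0)$, the following holds for all large $N$.*

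*(i) The stationary measure satisfies*
$$\pi_N(|M|\le m)\le e^{-N(V(m)-\varepsilon)}\qquad(0\le m\le1),$$
$$\pi_N(|M-m|\le\varepsilon)\ge e^{-N(V(m)+\varepsilon)}\qquad(-1\le m\le 1).$$

*(ii) Starting from $\oplus$, with probability at least $1-e^{-\varepsilon N/4}$,*
$$e^{(\mu-\varepsilon)N}\le\tau(0)\le\tau(-1+\varepsilon)\le e^{(\mu+\varepsilon)N}.$$

**Corollary 2.1.** *Let $\alpha,q>0$ and $\varepsilon\in(0,1)$. For every sufficiently small fixed $\beta$,*
$$\lim_{N\to\infty}\pi_N(M>1-\varepsilon)=\lim_{N\to\infty}\pi_N(M<-1+\varepsilon)=\tfrac12,$$
*and the total variation mixing time is at least $e^{(\mu-\varepsilon)N}$ for large $N$.*

The first assertion follows from mirror invariance and (i), applied with $m=1-\varepsilon$ and accuracy $\mu\varepsilon/2$. The second follows from (ii), since $\pi_N(M>0)\le1/2$.

**Unit exchange rate.** For $u>0$, put $J(u)=u(1-u)$ if $u\le1/2$, and $J(u)=1/4$ otherwise.

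**Theorem 2.2.** *Assume $q=1$ and*
$$J(\beta)<\frac{J(\alpha)}{1+\alpha}.\tag{4}$$
*Then $a\beta<\beta(1-\beta)$. For every $\varepsilon>0$ there is $c>0$ such that, for large $N$, the process started from $\oplus$ satisfies the following with probability at least $1-e^{-cN}$. For all $t\le e^{cN}$,*
$$M(t)\ge\tfrac14,\qquad |D_+(t)-\beta(1-\beta)t|\le\varepsilon(N+t),\qquad D_-(t)\le a\beta t+\varepsilon(N+t).$$

**Theorem 2.3.** *Assume $q=1$ and $\beta>\alpha/(1+\alpha)$. There is $C=C(\alpha,\beta)$ such that, for every initial configuration and every $t\ge N$,*
$$\mathbb E\big[(D_+(t)-D_-(t))^2\big]\le CNt .$$

Thus under (4) the two currents remain different for an exponentially long time. Under the assumption of Theorem 2.3, they agree on every time scale much larger than $N$. Both boundary curves have the expansion $\beta=\alpha-\alpha^2+O(\alpha^3)$ as $\alpha\to0$.

We do not locate the transition between these curves, nor decide whether the disputed low-density asymmetric phase exists (see [3, 5]). We also do not identify the rate function at fixed $\beta$. Theorem 2.1 determines it up to an error that vanishes with $\beta$.

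## 3 The case of small $\beta$

In this section $\alpha,q$ are fixed and $q_0=\min(1,q)$. Every statement has a mirror version, which we use freely.

### 3.1 Analysis of the boundary currents

We couple the process with the reduced walk. Give each transition in (1)–(2) its own Poisson clock, using $P_+$ and $P_-$ as the exit clocks. Merge the entry clock at site $N$ with the clock of $+0\to0+$ on the last bond. This gives a clock of rate $1+\alpha$, each ring of which is an entry attempt with probability $a$.

After the $i$-th positive exit, site $N$ stays empty until the next ring of the merged clock. Declare this ring an entry if $\xi_i^+=1$, and a jump attempt otherwise. Use fresh variables for all other rings, and make the mirror construction at site $1$. By construction,
$$D_s\le P_s,\qquad A_{-s}\ge\Xi_s(D_s)-1 .\tag{5}$$

We call an event *overwhelming* if, for every $R>0$, there is $\beta_0>0$ with the following property. For each $\beta<\beta_0$ and all large $N$, its complement has probability at most $e^{-RN}$, whatever the initial configuration.

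In the next three statements, $\delta,\varepsilon\in(0,1/2)$ and $T>0$ are fixed.

**Lemma 3.1.** *The following event is overwhelming. For every $t\le TN/\beta$ such that $n_+\le(1-\delta)N$ on $[0,t)$,*
$$P_-(t)-D_-(t)\le\varepsilon N .$$

**Lemma 3.2.** *The following event is overwhelming. For every $t\le TN/\beta$ such that $n_+\ge\delta N$ on $[0,t)$,*
$$A_-(t)\le\Xi_+(D_+(t))+n_0(0)+\varepsilon N .$$

**Corollary 3.1.** *Let $\mathcal S=\{\delta N\le n_+\le(1-\delta)N\}$. The following event is overwhelming. For every $t\le TN/\beta$ such that the process lies in $\mathcal S$ on $[0,t)$,*
$$n_+(t)\ge n_+(0)+X_+(t)-\varepsilon N,\qquad n_-(t)\le N-n_+(0)+X_-(t)+\varepsilon N .\tag{6}$$

*Proof of Lemma 3.1.* For $0\le\ell\le N$, set
$$Y_\ell=2^{\#\{x\le\ell:\ \eta_x=+\}-(1-\delta)\ell},\qquad Y=\sum_{\ell=0}^NY_\ell .$$
Then $1\le Y\le(N+1)2^N$. Call $\ell\in\{1,\dots,N-1\}$ a peak if $\eta_\ell=+$ and $\eta_{\ell+1}\ne+$. Let $\Pi$ be the sum of $Y_\ell$ over the peaks.

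Assume $n_+\le(1-\delta)N$, so that $Y_N\le Y_0=1$. The sequence $Y_\ell$ is multiplied by $2^\delta$ across a positive particle, and by $2^{-(1-\delta)}$ across any other site. Summing geometric series over its monotone runs gives
$$Y\le C_\delta(\Pi+2).$$
If $\eta_1=+$, the first run ends at a peak, and $\Pi\ge1$.

Consider the drift of $2^{-A_+}Y$, divided by $2^{-A_+}$.

- A jump at a peak halves the corresponding $Y_\ell$ and changes no other term. These jumps contribute at most $-q_0\Pi/2$.
- A positive entry doubles every $Y_\ell$ with $\ell\ge1$, which the prefactor cancels. Through $Y_0$, it contributes $-\frac\alpha2\mathbf 1_{\{\eta_1=0\}}$.
- No other transition increases $Y$.

The drift is therefore at most $-\kappa Y\mathbf 1_{\{\eta_1\ne-\}}$, where $\kappa>0$ depends only on $\alpha,q,\delta$.

The process $P_--D_-$ jumps by one at rate $\beta\mathbf 1_{\{\eta_1\neq-\}}$. Hence
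$$2^{-A_+}\,(1+\kappa/\beta)^{P_--D_-}\,Y$$
is a supermartingale until $n_+$ first exceeds $(1-\delta)N$. Moreover, $A_+\le N+P_+$. By Markov's inequality, for every $k>0$ the event in the lemma fails with probability at most
$$\mathbb P\big(P_+(TN/\beta)>kN\big)+(N+1)\,2^{(k+2)N}(1+\kappa/\beta)^{-\varepsilon N}.$$
The variable $P_+(TN/\beta)$ is Poisson with mean $TN$. Choose first $k$ large and then $\beta$ small. $\square$

*Proof of Lemma 3.2.* Let $B(t)$ count the positive exits and the negative entries that occur while $\eta_{N-1}\ne+$.

*Step one: reduction to $B$.* Consider a maximal time interval during which $\eta_N\ne+$. If a positive particle occupies $N-1$ at some moment of this interval, it stays there until the interval ends. So at most one entry in the interval is not counted by $B$.

Suppose the interval begins with the $i$-th positive exit. If this exit is not counted by $B$, then an entry occurs in the interval only if $\xi_i^+=1$. Consequently, for $t_0\le t$,
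$$A_-(t)-A_-(t_0)\le\Xi_+(D_+(t))+B(t)-B(t_0)+1 .\tag{7}$$
Take $t_0=N/\sqrt\beta$. Every entry fills an empty site, so for $t\le t_0$,
$$A_-(t)\le n_0(0)+P_+(t_0)+P_-(t_0).$$
The last two variables are Poisson with mean $\sqrt\beta N$. The event that their sum is at most $\varepsilon N/3$ is overwhelming. It remains to bound $B(t)-B(t_0)$ by $\varepsilon N/3$.

*Step two: a drift inequality.* Fix $\omega\ge24/q_0$, and $\gamma\in(0,1/2)$ with $\gamma^\delta\omega^2\le1/2$. Define weights
$$w(+)=\gamma,\qquad w(-)=\omega,\qquad w(0)=\omega^2,$$
and put
$$Z_\ell=\prod_{x>N-\ell}w(\eta_x),\qquad 1\le\ell\le N.$$
Let $Z$ be the sum of $Z_\ell$ over those $\ell$ for which the last $\ell$ sites are not all positive. Set
$$W=1+\omega^{-2}Z,\qquad\theta=\sqrt\omega .$$
We claim that, for small $\beta$ and large $N$, the drift of $\theta^BW$ on $\{n_+\ge\delta N\}$ is at most
$$\theta^B\,\big[\,3\beta-\kappa(W-1)\,\big],\qquad\kappa=q_0/12 .\tag{8}$$
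On this set, $Z_N\le\gamma^{\delta N}\omega^{2N}\le2^{-N}$. We examine each kind of transition, omitting the factor $\theta^B$.

*Jumps of positive particles.* Now call $\ell<N$ a peak if $\eta_{N-\ell}=+$ and $\eta_{N-\ell+1}\neq+$. Let $\Pi$ be the sum of $Z_\ell$ over the peaks. The sequence $Z_\ell$ at least halves across a positive particle and at least doubles across any other site. Hence $Z\le3\Pi+2Z_N$. A jump at a peak at least halves that term and changes no other. These jumps contribute at most
$$-\tfrac{q_0}{6}\,\omega^{-2}(Z-2Z_N).$$

*Jumps $0-\to-0$.* Such a jump on the bond $(N-\ell,N-\ell+1)$ replaces $Z_\ell$ by $\omega Z_\ell=Z_{\ell+1}/\omega$. These jumps contribute at most $\omega^{-3}Z$.

*Transitions at site $1$.* They affect only $Z_N$, and contribute at most $\beta Z_N$.

*Negative entries.* They divide $Z$ by $\omega$. An uncounted entry thus decreases $W$. Just before a counted entry, $Z\ge Z_2\ge\omega^3$, and the change is
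$$\theta(1+\omega^{-3}Z)-(1+\omega^{-2}Z)\le\theta-\tfrac12\omega^{-2}Z\le0 .$$

*Positive exits.* After an exit, the value of $W$ is at most $3+Z/\gamma$, with $Z$ evaluated before the exit. An uncounted exit therefore changes $W$ by at most $2+Z/\gamma$. Before a counted exit, $Z\ge Z_2\ge\gamma\omega$, so the change is at most $\theta(3+Z/\gamma)\le C_{\omega,\gamma}Z$. Exits contribute at most $\beta(2+C_{\omega,\gamma}Z)$.

Adding these bounds proves (8). Since $\theta\ge1$, the bracket in (8) also bounds the drift of $W$ itself.

*Step three: conclusion.* Let $\sigma$ be the first time at which $n_+<\delta N$. By the bound on the drift of $W$, for small $\beta$ and large $N$,
$$\mathbb E\big[W(t_0);\,t_0<\sigma\big]\le e^{-\kappa t_0}(1+N\omega^{2N})+1+3\beta/\kappa\le3 .$$
By (8), the process $\theta^{B(t)-B(t_0)}W(t)e^{-3\beta(t-t_0)}$ is a supermartingale from $t_0$ until $\sigma$. Thus
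$$\mathbb P\big(t_0<\sigma,\ B(\sigma\wedge TN/\beta)-B(t_0)>\varepsilon N/3\big)\le3\,e^{3TN}\,\omega^{-\varepsilon N/6}.$$
Since $\omega$ can be taken arbitrarily large, (7) gives the result. $\square$

*Proof of Corollary 3.1.* Apply both lemmas with $\varepsilon/2$. By (5),
$$A_+\ge\Xi_-(P_-)-(P_--D_-)-1,\qquad D_+\le P_+,$$
which gives the first inequality. For the second, use $\Xi_+(D_+)\le\Xi_+(P_+)$, the bound on $P_--D_-$, and $n_-(0)+n_0(0)=N-n_+(0)$. $\square$

### 3.2 Upper bound and stability of the wells

We follow the excursion scheme of [7]. Fix a small $\delta>0$ and define the wells
$$\mathcal W_s=\{n_s>(1-\delta)N\},\qquad\mathcal W=\mathcal W_+\cup\mathcal W_- .$$
Write $\tau_{\mathcal A}$ for the hitting time of a set $\mathcal A$. For the rest of Section 3, $C$ denotes constants depending only on $\alpha$. We take $\beta$ small in terms of $\delta$, and then $N$ large, so that the overwhelming events we use fail with probability at most $e^{-(\mu+4)N}$.

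The walk $X_-$ has drift $-(1-a)\beta$. By Chernoff's bound, there is $T_0=T_0(\alpha)$ such that
$$\mathbb P\big(X_-(T_0N/\beta)\ge-2N\big)\le e^{-(\mu+4)N}.$$
Since $n_-\ge0$, the second inequality in (6) yields, for any initial configuration,
$$\mathbb P\big(\text{the process stays in }\mathcal S\text{ on }[0,T_0N/\beta)\big)\le2e^{-(\mu+4)N}.\tag{9}$$

**Lemma 3.3.** *If initially $(1-2\delta)N\le n_+\le(1-\delta)N$, then for $m\in[0,1]$,*
$$\mathbb P\big(\tau(m)<\tau_{\mathcal W_+}\big)\le e^{-N(V(m)-C\delta)} .$$

**Lemma 3.4.** *(a) If initially $\eta_1=-$ and $n_+\le bN$, with $b\in[\delta,1]$, then*
$$\mathbb P\big(\tau_{\mathcal W_-}\le3bN/\beta\big)\ge\tfrac14e^{-3bN}.$$

*(b) From any configuration,*
$$\mathbb P\big(\tau_{\mathcal W}\le(T_0+1)N/\beta\big)\ge\tfrac18e^{-9\delta N},\qquad\mathbb E\,\tau_{\mathcal W}\le e^{10\delta N}.$$

*Proof of Lemma 3.3.* Let $t$ be the minimum of $\tau(m)$ and the exit time from $\mathcal S$. On the event considered, at time $t$ either $M\le m$ or $n_+<\delta N$. Since $r\ge\mu$, in both cases
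$$\mu(N-n_+(t))+rn_-(t)\ge\mu N(1-m-\delta).$$
By (9), outside an event of probability $3e^{-(\mu+4)N}$, we may apply (6) at time $t$ with $\varepsilon=\delta$. This gives
$$-\mu X_+(t)+rX_-(t)\ge N(V(m)-C\delta).$$
By (3), $e^{-\mu X_++rX_-}$ is a martingale of mean one. Doob's maximal inequality concludes the proof. $\square$

*Proof of Lemma 3.4.* (a) Let $t=3bN/\beta$. The event $\{P_-(t)=0,\ P_+(t)\ge2bN\}$ has probability at least $\frac12e^{-3bN}$. On it, the negative particle stays at site $1$, so no positive particle enters. Hence $D_+(t)\le bN$, and $P_+(t)-D_+(t)\ge\delta N$. By the mirror version of Lemma 3.1 with $\varepsilon=\delta/2$, the process has visited $\mathcal W_-$, except on an event of probability $e^{-4N}$.

(b) Let $t_1=\delta N/\beta$ and $t_2=t_1+T_0N/\beta$. With probability tending to one, all of the following hold.

- Each of $P_\pm$ rings between $\delta N/2$ and $2\delta N$ times in every subinterval of $[0,t_2]$ of length $t_1$.
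- The event of Lemma 3.1 holds on $[0,t_2]$ with $\varepsilon=\delta/4$.
- The process is outside $\mathcal S$ at some time $u\in[t_1,t_2]$. This is (9) and the Markov property.

Suppose also that $\mathcal W$ is not visited by time $t_2$. Then $n_+(u)<\delta N$. Since $n_+$ decreases only at rings of $P_+$, we have $n_+\le3\delta N$ throughout $[u-t_1,u]$. In this interval $P_-$ rings at least $\delta N/2$ times, and at most $\delta N/4$ of these rings fail to produce an exit. So $\eta_1=-$ at some moment of the interval.

Thus, with probability at least $1/2$, the process visits $\mathcal W$ or $\{\eta_1=-,\ n_+\le3\delta N\}$ by time $t_2$. Apply (a) with $b=3\delta$. The bound on the mean follows by repeated trials. $\square$

We now prove the first inequality of Theorem 2.1(i). For $\mathcal A\subset\mathcal W^c$, let $g(\eta)$ be the expected time spent in $\mathcal A$ before $\tau_{\mathcal W}$. Let $\mathcal L$ be the generator and $c(\eta,\eta')$ the jump rates. Since $\mathcal Lg=-\mathbf 1_{\mathcal A}$ off $\mathcal W$ and $\pi_N(\mathcal Lg)=0$,
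$$\pi_N(\mathcal A)=\sum_{\eta\in\mathcal W}\ \sum_{\eta'\notin\mathcal W}\pi_N(\eta)\,c(\eta,\eta')\,g(\eta').\tag{10}$$
The process leaves a well at rate at most $\beta\le1$. It lands in a configuration covered by Lemma 3.3 or its mirror version.

Take $\mathcal A=\{|M|\le m\}$ with $m\le1-2\delta$. By Lemmas 3.3 and 3.4(b), each such landing point has
$$g(\eta')\le e^{-N(V(m)-C\delta)}\,e^{10\delta N}.$$
This proves the inequality when $\delta$ is small in terms of $\varepsilon$. For $m>1-2\delta$ it is then trivial.

Taking $\mathcal A=\mathcal W^c$ in (10), and using mirror invariance, also gives
$$\pi_N(\mathcal W_+)\ge e^{-11\delta N}.\tag{11}$$

Finally, the expected number of departures from $\mathcal W_+$ before time $t$ is at most $\beta t$. By Lemma 3.3,
$$\mathbb P_\oplus(\tau(0)\le t)\le t\,e^{-N(\mu-C\delta)} .$$
This is the lower bound on $\tau(0)$ in Theorem 2.1(ii).

### 3.3 Lower bound and construction of a fluctuation path

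**Lemma 3.5.** *For each $m\in[0,1]$ there is a deterministic time $t_m$ such that, from every configuration in $\mathcal W_+$,*
$$\mathbb P\big(|M(t_m)-m|\le C\delta\big)\ge e^{-N(V(m)+C\delta)} .$$
*Moreover, from every such configuration,*
$$\mathbb P\big(\tau_{\mathcal W_-}\le CN/\beta\big)\ge e^{-N(\mu+C\delta)} .$$

*Proof of Lemma 3.5. Step one: building a queue.* Let $t_1=8\delta N/(a\beta)$. The event
$$P_-(t_1)=0,\qquad P_+(t_1)\le9\delta N/a,\qquad\Xi_+(P_+(t_1))\ge7\delta N$$
has probability at least $\frac12e^{-8\delta N/a}$. On it, $n_+\ge(1-10\delta/a)N$ throughout $[0,t_1]$, and no negative particle exits.

The mirror version of Lemma 3.1 gives $P_+(t_1)-D_+(t_1)\le\delta N$, outside a negligible event. By (5), $A_-(t_1)\ge6\delta N-1$. So, with probability at least $e^{-C\delta N}$, the configuration at time $t_1$ satisfies
$$n_+\ge(1-10\delta/a)N,\qquad n_-\ge5\delta N .\tag{12}$$

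*Step two: draining the jam.* Restart the construction of Section 3.1 from a configuration satisfying (12). Set
$$\lambda=\big(1-m-(10/a+4)\delta\big)^+,\qquad t_2=\frac{\lambda N}{\beta v}.$$
The walk $X$ is driven by four Poisson processes, namely the rings of $P_\pm$ with mark $0$ or $1$. Tilt their law by $e^{-\mu X_+(t_2)+rX_-(t_2)}$. They remain Poisson processes, with rates equal to $\beta$ times positive constants. By (3), the walk then has drift $(-\beta v,0)$.

Let $\mathcal T$ be the event that each of the four processes stays within $\delta N/4$ of its tilted mean on $[0,t_2]$. Its tilted probability tends to one, uniformly in $m$. On $\mathcal T$,
$$|X_+(t)+\beta vt|\le\delta N,\qquad|X_-(t)|\le\delta N\qquad(t\le t_2).$$
Undoing the tilt gives
$$\mathbb P(\mathcal T)\ge\tfrac12\,e^{-N(\mu\lambda+(\mu+r)\delta)} .$$
We may intersect $\mathcal T$ with the events of Lemma 3.1 and Corollary 3.1, and their mirror versions, with $\varepsilon=\delta$. This loses at most half of the last bound.

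As long as $n_+$ and $n_-$ are both at least $\delta N$, both (6) and its mirror version apply. Their lower bounds give $n_+\ge2\delta N$ and $n_-\ge3\delta N$. So they apply on all of $[0,t_2]$, and yield
$$|n_+(t)-(N-\beta vt)|\le C\delta N,\qquad n_-(t)\le C\delta N .$$
The first assertion follows with $t_m=t_1+t_2$.

*Step three: reaching the other well.* Take $m=0$. On $\mathcal T$, for a suitable $C$, the clock $P_-$ rings at least $2\delta N$ times during the last $C\delta N/\beta$ units of time before $t_2$. By Lemma 3.1, one of these rings produces an exit. Just before it, $\eta_1=-$ and $n_+\le C\delta N$. The strong Markov property and Lemma 3.4(a) give the second assertion. $\square$

By stationarity, (11) and Lemma 3.5,
$$\pi_N(|M-m|\le C\delta)\ge e^{-N(V(m)+C\delta)}\qquad(0\le m\le1).$$
Mirror invariance extends this to negative $m$, which completes the proof of Theorem 2.1(i).

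By Lemmas 3.4(b) and 3.5, from any configuration the process reaches $\mathcal W_-$ within time $CN/\beta$ with probability at least $e^{-N(\mu+C\delta)}$. Repeated trials give $\mathbb E\,\tau_{\mathcal W_-}\le e^{N(\mu+C\delta)}$. Since $M<-1+2\delta$ on $\mathcal W_-$, Markov's inequality completes the proof of (ii). $\square$

## 4 The case $q=1$

We now use a single clock of rate one on each bond. When it rings, the two states are put in increasing order for $-<0<+$. We write $D_s(u,t)$ and $A_s(u,t)$ for increments over $(u,t]$.

In Sections 4.1 and 4.2 we assume (4), and set
$$J=J(\beta),\qquad K=J(\alpha),\qquad d=J/(1-a).$$
The right side of (4) is at most $3-2\sqrt2<3/16$. Hence
$$\beta<\tfrac14,\qquad J=\beta(1-\beta),\qquad d<K\le\tfrac14,\qquad a\beta<J .\tag{13}$$
The last inequality holds because $\beta\le2J<1-a$.

### 4.1 Backward paths

Define the height function
$$h_t(x)=D_+(t)+\#\{y>x:\eta_y(t)=+\},\qquad0\le x\le N .$$
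Thus $n_+=h(0)-h(N)$. We attach *rings* to each $x$ as follows.

- For $0<x<N$, they are the rings of the bond $(x,x+1)$.
- For $x=N$, they are the rings of the positive exit clock.
- For $x=0$, they are the rings of the positive entry clock that occur while $\eta_1\ne-$.

At a ring at $x$, the height is updated by
$$h(x)\leftarrow\min\{h(x-1),\,h(x+1)+1\},\tag{14}$$
where a term is omitted if it refers to a site outside $\{0,\dots,N\}$.

A *path* runs backward in time. It stays at $x$ until it meets a ring at $x$. It must then step to $x-1$ at cost $0$, or to $x+1$ at cost $1$, remaining in $\{0,\dots,N\}$. It *avoids* a site if it does not visit that site between its endpoints.

Let $g$ be any height function with $g(x-1)-g(x)\in\{0,1\}$. Suppose that, at the sites visited by a path from $(t,x)$ to $(u,y)$, the function $g$ changes only at the above rings. Following the path step by step gives
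$$\text{cost}\ge g_t(x)-g_u(y).\tag{15}$$
By (14), every point is the start of an *optimal* path, along which (15) is an equality for $g=h$.

Let $U(u,t)$ be the time spent in $[u,t]$ with $\eta_1\neq-$.

**Lemma 4.1.** *Fix $L\ge1$ and a small $\varepsilon>0$. There is $c>0$ such that, for large $N$, with probability at least $1-e^{-cN}$, the following statements and their mirror versions hold. They concern all $0\le u\le t\le e^{cN}$ with $t-u\le2LN$, and all paths from $(t,x)$ to $(u,y)$.*

*(a) If the path avoids $0$ and $N$, then for $\rho\in\{\beta,\frac12,1-\beta\}$,*
$$\mathrm{cost}\ge\rho(1-\rho)(t-u)+\rho(y-x)-\varepsilon N .$$
*For $\rho=1-\beta$, it is enough that the path avoid $0$.*

*(b) If $x=y=0$ and the path avoids $N$, then $\mathrm{cost}\ge K\,U(u,t)-\varepsilon N$.*

*(c) $D_+(u,t)\le J(t-u)+9\varepsilon N$.*

*(d) We have*
$$U(u,t)\ge t-u-D_-(u,t)/\beta-\varepsilon N,$$
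$$A_-(u,t)\le a\,[\,t-u-D_+(u,t)/\beta\,]+\varepsilon N .$$

*Proof of Lemma 4.1.* By the Markov property and a union bound, it suffices to treat $t\le4LN$ with an exponentially small failure probability, uniformly in the initial configuration.

For TASEP on $\{1,\dots,N\}$ with entry rate $\rho$ and exit rate $1-\rho$, the Bernoulli product measure of density $\rho$ is invariant [11]. Let $g$ be the height function of this stationary process. Outside an event of exponentially small probability,
$$\big|g_t(x)-g_u(y)-\rho(1-\rho)(t-u)-\rho(y-x)\big|\le\varepsilon N/2\tag{16}$$
for all $x,y$ and all $u,t\le4LN$.

To see this, note that at a fixed time the spatial increments of $g$, and the total jump rate, are within any prescribed multiple of $N$ of their means, up to exponentially small probability. The expected number of rings is $O(N^2)$, so by stationarity this holds at all times simultaneously. Finally, $\sum_xg_t(x)$ minus the time integral of the total jump rate is a martingale, with unit jumps at rate at most $N+1$. Its exponential concentration gives (16).

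(a) Run this TASEP with our bulk clocks and its own boundary clocks. When $\rho=1-\beta$, use our exit clock instead. Apply (15) and (16). Steps at the endpoints contribute $O(1)$.

(b) Take $\rho=\min(\alpha,1/2)$. Use our bulk clocks, our entry clock thinned to rate $\rho$, and a separate exit clock. Discard all rings that occur while $\eta_1=-$. This selection is predictable, so on the time scale $U(0,t)$ the remaining rings are independent Poisson processes. Thus (16) holds with $U(u,t)$ in place of $t-u$, and (15) applies.

(c) Let $g$ be the process of (a) with $\rho=1-\beta$. Follow a $g$-optimal path from $(t,N)$ down to time $u$. Consider a piece from $(t',N)$ to $(u',y)$ that avoids both ends. By (16), its cost is at most
$$J(t'-u')-(1-\beta)(N-y)+\varepsilon N.$$
By (a), its cost is at least
$$\tfrac14(t'-u')-\tfrac12(N-y)-\varepsilon N.$$
Hence $N-y\le8\varepsilon N$. The whole path therefore stays within $8\varepsilon N$ of $N$, and is also a path for $h$. Its cost is at most $J(t-u)+\varepsilon N$, and its endpoint $y$ satisfies $h_u(y)\le h_u(N)+8\varepsilon N$. Now apply (15) to $h$.

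(d) Each boundary count differs from its compensator by at most any prescribed multiple of $N$, up to exponentially small probability. This gives the first inequality.

For the second, let $T_+,T_0,T_-$ be the times spent by site $N$ in each state during $[u,t]$. Up to the same errors,
$$D_+=\beta T_+,\qquad A_-=\alpha T_0,\qquad A_-\le T_-.$$
The last relation holds because a negative particle leaves site $N$ at rate at most one. Since $T_++T_0+T_-=t-u$, the result follows. $\square$

### 4.2 Persistence of the jam

*Proof of Theorem 2.2.* By (13), we can choose $L\ge1$ with
$$(J-a\beta)L\ge1,\qquad\big(K(1-a)-J\big)L\ge4 .$$
We work on the event of Lemma 4.1, with $\varepsilon$ small. Constants in $O(\cdot)$ depend only on $\alpha$ and $\beta$.

Suppose that, for some $t^*\le e^{cN}$,
$$D_+(u,t)\ge J(t-u)-11\varepsilon N\qquad(0\le u\le t\le t^*,\ t-u\le LN).\tag{17}$$
We show that (17) then holds with $10$ in place of $11$. Since $J\le1$, it then extends to $t^*+\varepsilon N$, and by induction to $e^{cN}$. All times below are at most $t^*$.

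*Step one: few negative particles.* By (17) and Lemma 4.1(d),
$$A_-(u,t)\le a\beta(t-u)+O(\varepsilon N)\qquad(t-u\le LN).\tag{18}$$
Let $h^-$ be the mirror height function. Follow an $h^-$-optimal path from $(t,N)$ until it reaches site $0$ or time $(t-LN)^+$. Call the endpoint $(u,y)$.

Split the path at its last visit to $N$. Apply Lemma 4.1(a) with $\rho=1-\beta$ to the first piece, and with $\rho=\beta$ to the second. The total cost is at least $J(t-u)-\beta N-O(\varepsilon N)$. With (18), this gives
$$n_-(t)\le\beta N-(J-a\beta)(t-u)+h_u^-(0)-h^-_u(y)+O(\varepsilon N).$$
The height difference vanishes if $y=0$ or $u=0$. Otherwise it is at most $N$, and $t-u=LN$. In all cases,
$$n_-(t)\le\beta N+O(\varepsilon N).\tag{19}$$

*Step two: many positive particles.* We have $D_-(u,t)\le n_-(u)+A_-(u,t)$. Combine this with (18), (19) and Lemma 4.1(b),(d). A path from $0$ to $0$ that avoids $N$, of duration $\Delta\le LN$, then has
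$$\mathrm{cost}\ge K\,[(1-a)\Delta-N]^+-O(\varepsilon N)\ge J\Delta-dN-O(\varepsilon N).\tag{20}$$

Now take any path of duration $LN$ that avoids $N$. Split it at its first and last visits to $0$, if there are any. Apply the first bound in (20) to the middle piece, and Lemma 4.1(a) with $\rho=1/2$ to the other pieces. Its cost is at least
$$K(1-a)LN-2N-O(\varepsilon N).$$
On the other hand, by Lemma 4.1(c), an optimal path of this duration costs at most $JLN+N+O(\varepsilon N)$. By the choice of $L$,
$$\text{an optimal path cannot avoid }N\text{ for a time }LN.\tag{21}$$

Follow an optimal path from $(t,0)$ until it reaches site $N$ or time $0$, at the point $(u,y)$. By (21), $t-u\le LN$. Split it at its last visit to $0$. By (20) and Lemma 4.1(a) with $\rho=1-\beta$, its cost is at least
$$J(t-u)-dN+(1-\beta)y-O(\varepsilon N).$$
In both cases $h_u(y)\ge h_u(N)+(1-\beta)(N-y)$, because the process starts from $\oplus$. Subtracting the upper bound of Lemma 4.1(c) on $h_t(N)$ gives
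$$n_+(t)\ge(1-\beta-d)N-O(\varepsilon N).\tag{22}$$

*Step three: the exit remains saturated.* An optimal path from $(t,N)$ never reaches $0$. Otherwise, it contains a piece from some $(t',N)$ to some $(u',0)$ that avoids both ends. By (21), its duration is at most $LN$. Lemma 4.1(a) with $\rho=\beta$, together with (22), would give
$$D_+(u',t')=\mathrm{cost}+n_+(u')\ge J(t'-u')+(1-2\beta-d)N-O(\varepsilon N).$$
This contradicts Lemma 4.1(c), since $1-2\beta-d>1/4$.

Let $t-LN\le u\le t$. Follow this path below time $u$ until it is at site $N$ or at time $0$, and call that time $u'$. By (21), $t-u'\le2LN$. Lemma 4.1(a) with $\rho=1-\beta$ gives
$$h_t(N)\ge h_{u'}(N)+J(t-u')-\varepsilon N .$$
When $u'=0$, we have used $h_0(y)=N-y$. By Lemma 4.1(c),
$$h_u(N)\le h_{u'}(N)+J(u-u')+9\varepsilon N .$$
Subtracting proves (17) with $10$ in place of $11$.

Thus (17), (18), (19) and (22) hold up to time $e^{cN}$. The last two give $M\ge1-2\beta-d-O(\varepsilon)\ge1/4$ for small $\varepsilon$. The bounds on the currents follow by summing (17), (18) and Lemma 4.1(c) over consecutive intervals, and using $D_-\le A_-$. $\square$

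### 4.3 Absence of symmetry breaking

*Proof of Theorem 2.3.* Every update is nondecreasing for the sitewise order induced by $-<0<+$. Processes driven by the same clocks therefore remain ordered, and lie between those started from $\ominus$ and $\oplus$.

Fix $t$. For a function $F$ of the configuration, set
$$\langle F\rangle=\int_0^t\big(\mathbb E_\oplus F(\eta(u))-\mathbb E_\ominus F(\eta(u))\big)\,du .$$
This is nonnegative when $F$ is nondecreasing. Put
$$\Delta=\mathbb E_\oplus D_+(t)-\mathbb E_\ominus D_+(t),\qquad e=\langle\mathbf 1_{\{\eta_1=+\}}\rangle,\qquad j=\langle\mathbf 1_{\{\eta_1=+,\,\eta_2\ne+\}}\rangle .$$
Then $e-j=\lang\mathbf 1_{\{\eta_1=\eta_2=+\}}\rangle\ge0$. By mirror symmetry,
$$\langle\mathbf 1_{\{\eta_1=-\}}\rangle=-\langle\mathbf 1_{\{\eta_N=+\}}\rangle=-\Delta/\beta .$$
The expected numbers of positive entries thus differ by $\alpha\langle\mathbf 1_{\{\eta_1=0\}}\rangle=\alpha(\Delta/\beta-e)$.

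At time $t$, the upper process has at least as many positive particles as the lower one, both at site $1$ and on $\{2,\dots,N\}$. Conservation of particles gives
$$1+\alpha(\Delta/\beta-e)-j\ge0,\qquad N-1+j-\Delta\ge0 .$$
Using $e\ge j$, we obtain $\Delta\le N+a\Delta/\beta$. Hence, for all $t$,
$$\Delta\le\frac{\beta N}{\beta-a}.$$

Let $\Phi(\eta,t)=\mathbb E_\eta[D_+(t)-D_-(t)]$. By mirror symmetry and monotonicity, both $\mathbb E_\eta D_+(t)$ and $\mathbb E_\eta D_-(t)$ lie between $\mathbb E_\ominus D_+(t)$ and $\mathbb E_\oplus D_+(t)$. So $|\Phi|\le\beta N/(\beta-a)$.

The process
$$D_+(u)-D_-(u)+\Phi(\eta(u),t-u),\qquad0\le u\le t,$$
is a martingale that starts at $O(N)$ and ends at $D_+(t)-D_-(t)$. Its increments over intervals of length at most $N$ have second moment $O(N^2)$. For $t\ge N$, at most $2t/N$ such intervals cover $[0,t]$. Orthogonality of the increments gives the result. $\square$
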